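\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\bd}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\supp}{supp}

\title[The Shelukhin-Hofer diameter]{On the Shelukhin-Hofer diameter of overtwisted contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  We prove that the Shelukhin-Hofer norm is bounded on the universal cover of the contactomorphism group of every closed overtwisted contact manifold, in every dimension. We also prove boundedness for several tight manifolds, including the case of $T^{n}\times S^{n+1}$ left open by Hedicke and Shelukhin.
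\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}

The Shelukhin-Hofer norm \cite{She} is the contact analogue of Hofer's norm: it measures how large a contact Hamiltonian must be in order to generate a given contactomorphism. A basic problem is to decide for which closed contact manifolds $Y$ it is bounded. Here and below the norm is taken on the universal cover of the contactomorphism group; see \S\ref{sec:distance}.

The norm is unbounded if $Y$ is orderable, that is, has no contractible positive loop of contactomorphisms. In the other direction, Hedicke and Shelukhin \cite{HS} prove:

{\itshape If $Y$ has a supporting open book with subcritical Weinstein pages, then the Shelukhin-Hofer norm is bounded.}

No overtwisted manifold has such an open book. For their other non-orderable examples, such as $T^{n}\times S^{n+1}$, they control the norm only along Reeb flows or on strict contactomorphisms. This leads them to ask whether the norm can be unbounded on a non-orderable manifold.

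Our main result settles the boundedness problem for all overtwisted manifolds.

\begin{theorem}\label{theorem:main}
  Let $(Y^{2n+1},\xi)$, $n\ge 1$, be a closed connected overtwisted contact manifold with contact form $\alpha$. There is a constant $C$ such that every contact isotopy of $Y$ is homotopic, with fixed endpoints, to one of Shelukhin-Hofer length at most $C$.
\end{theorem}

In particular, every Legendrian isotopy class in $Y$, loose or not, has finite diameter for the induced distance. The method also applies to tight manifolds.

\begin{theorem}\label{theorem:tight}
  The same conclusion holds for:
  \begin{enumerate}[label=\textup{(\alph*)}]
  \item closed contact manifolds with $n\ge 2$ supported by an open book with Weinstein pages, such that each $n$-cell of the skeleton of a page is loose in the complement of the rest of the skeleton;
  \item the ideal boundary of $W\times \C$, where $W$ is a Weinstein manifold of finite type and dimension at least $4$, and the standard $S^{1}\times S^{2}$;
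  \item the ideal boundary of $W\times \C^{2}$, where $W$ is a Liouville manifold of finite type.
  \end{enumerate}
\end{theorem}

The proof develops the construction of Cant and Hedicke \cite{CH}. They cut off a focusing flow on the sphere so that its length stays bounded for all time, and they then move the point of concentration at almost no cost. For us the role of that point is played by the skeleton $L$ of a page, and there are three steps:
\begin{enumerate}
\item A cut-off focusing flow shows that, up to a constant, only the Hamiltonian along the moving skeleton has to be paid for.
\item Where $L$ lies near a non-coisotropic set, a small and fast loop cancels most of this Hamiltonian. The same can be arranged on cells whose complement is overtwisted.
\item The complement of the whole of $L$ is tight. We therefore move $L$ so that it meets some overtwisted disk only near a contact submanifold of codimension two. Step (2) applies to that part of $L$, and also to the remainder.
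\end{enumerate}
The outcome is an inequality $\abs{\varphi}\le \frac{3}{4}\abs{\varphi}+C$.

\subsection{Shelukhin-Hofer distance}
\label{sec:distance}

Let $O$ be a manifold with a contact form $\alpha$. Write $\G(O)$ for the group of compactly supported contact isotopies starting at the identity, modulo homotopy with fixed endpoints. A piecewise smooth path $a_{t}$ in $\G(O)$ has a contact Hamiltonian $H_{t}$, defined by $H_{t}\circ a_{t}=\alpha(\bd_{t}a_{t})$, and its \emph{length} is $\int\max\abs{H_{t}}\d t$. The norm $\abs{\varphi}$ is the infimum of the lengths of paths from $\id$ to $\varphi$. It is symmetric and subadditive. The \emph{scaling factor} $m_{c}$ of a contactomorphism $c$ is defined by $c^{*}\alpha=m_{c}\alpha$.

\subsection{On earlier work}
\label{sec:earlier}

To our knowledge, the norm was not known to be bounded on any overtwisted manifold. Boundedness implies non-orderability by \cite{HS}, and the first example of a non-orderable overtwisted manifold, a structure on $S^{3}$, is due to Hedicke \cite{Hed}. Nakamura \cite{Nak} approximates isotopies of loose Legendrians by isotopies of bounded energy, and del Pino and Nakamura \cite{dPN} give energy bounds for Legendrians which avoid an overtwisted disk. Step (2) is inspired by \cite{Nak}, although we use a different argument. These results do not apply to the skeleton $L$ of an overtwisted manifold, since $L$ meets every overtwisted disk.

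Step (1) is known: the flow appears in \cite{CM} and the bound in \cite{HS}. We reprove it with the cut-off of \cite{CH}. The commutator argument in \S\ref{sec:slack} is Usher's \cite{Ush}; see \cite{RZ} for the contact setting.

Theorems \ref{theorem:main} and \ref{theorem:tight} cover the explicit non-orderable examples of \cite{EKP,HS,Hed}. We do not decide whether the norm is bounded on \emph{every} non-orderable manifold.

\subsection{Flexibility results used in the proof}
\label{sec:flexibility}

Corners are rounded without comment. We use the following facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Let $O$ be connected and overtwisted. Any contact structure on a closed ball of the same dimension embeds in $O$ with overtwisted complement. If $P\subset O$ is a compact domain with connected overtwisted complement, and $N$ is a compact contact manifold obtained from $P$ by adding a collar, then the inclusion of $P$ extends to a contact embedding $N\to O$. In both cases there is no formal obstruction, and the statement follows from the relative existence and uniqueness theorems for overtwisted structures \cite{Eli}, \cite[Theorems 1.1 and 1.2]{BEM}.
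\item\label{F2} Let $n\ge 2$. A formal Legendrian embedding which is Legendrian outside a compact set is formally isotopic, with compact support, to a loose Legendrian. Two loose Legendrians which are formally isotopic with compact support are related by a compactly supported contact isotopy. Here each component is required to be loose in the complement of the others. See \cite{Mur} and \cite[\S 7.7]{CE}.
\item\label{F3} The product of a compact overtwisted $3$-manifold with a large ball in $\C^{n-1}$ is overtwisted. So is the sphere given by the open book with page $T^{*}S^{n}$ and monodromy a negative Dehn twist. For $n\ge 2$, a Legendrian with connected overtwisted complement is loose. See \cite{CMP}.
\item\label{F4} For $n=1$ and any $N$, a Legendrian curve with connected overtwisted complement is an $N$-fold stabilization, with all signs equal. Indeed, connected sum with the boundary of an overtwisted disk undoes one stabilization, and one can use $N$ parallel disks; see \cite{Dym,DG1}.
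\end{enumerate}

\section{Construction of the short isotopy}
\label{sec:construction}

Step (1) is carried out in \S\ref{sec:lengths} and \S\ref{sec:focusing}. Step (2) occupies \S\ref{sec:slack} to \S\ref{sec:cells}, and its main estimate is Lemma \ref{lemma:chart}. Step (3) is in \S\ref{sec:threading}, and the theorems are deduced in \S\ref{sec:conclusion}.

\subsection{Lengths measured along a subset}
\label{sec:lengths}

For a closed set $A\subset O$ and $\kappa\ge 0$, define the weighted length of a path by:
\begin{equation*}
  \ell_{A,\kappa}(a)=\int\Big(\sup_{a_{t}(A)}\abs{H_{t}}+\kappa\max_{O}\abs{H_{t}}\Big)\d t.
\end{equation*}
Let $d_{A,\kappa}$ be the induced pseudo-distance on $\G(O)$. Right multiplication does not change Hamiltonians, so:
\begin{equation}\label{eq:right}
  d_{c(A),\kappa}(a,b)=d_{A,\kappa}(ac,bc).
\end{equation}
Moreover, $\mu=d_{A,\kappa}$ satisfies:
\begin{equation}\label{eq:lipschitz}
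  \mu(a,b)\le (1+\kappa)\abs{ba^{-1}},\qquad \mu(ca,cb)\le (\max m_{c})\,\mu(a,b).
\end{equation}

\begin{lemma}\label{lemma:cutoff}
  If $a_{0}=\id$ and $\ell_{A,0}(a)<c$, then there is an isotopy $f_{t}$ of length less than $c$ which agrees with $a_{t}$ near $A$. In particular $a_{1}=f_{1}s$, where $s$ is represented by an isotopy supported in $O\setminus A$.
\end{lemma}
\begin{proof}
  Multiply $H_{t}$ by a function with values in $[0,1]$ which equals $1$ near the trace $\set{(t,a_{t}(p)):p\in A}$ and is supported where $\abs{H_{t}}<\sup_{a_{t}(A)}\abs{H_{t}}+\epsilon$. Let $f_{t}$ be the resulting isotopy, and represent $s$ by $f_{t}^{-1}a_{t}$.
\end{proof}

The same cut-off extends an isotopy which is defined only near a compact set $A$.

Let $\mu$ be any pseudo-distance satisfying \eqref{eq:lipschitz}. For a compactly supported function $H$ with flow $h_{\tau}$, put:
\begin{equation*}
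  \mu'(a,H)=\limsup_{\tau\to 0^{+}}\tau^{-1}\mu(a,h_{\tau}a).
\end{equation*}

\begin{lemma}\label{lemma:dini}
  One has $\mu'(a,H_{1}\pm H_{2})\le \mu'(a,H_{1})+\mu'(a,H_{2})$. If a path $a_{t}$ satisfies $\mu'(a_{t},H_{t})\le e(t)$ with $e$ integrable, then $\mu(a_{0},a_{1})\le \int e(t)\d t$.
\end{lemma}
\begin{proof}
  Two smooth paths with the same initial point and the same initial Hamiltonian differ at time $\tau$ by an element of norm $O(\tau^{2})$. Hence either path may be used to compute $\mu'$. For $H_{1}-H_{2}$ use the path $h^{2}_{-\tau}h^{1}_{\tau}a$, and note that:
  \begin{equation*}
    \mu(a,h^{2}_{-\tau}h^{1}_{\tau}a)\le (1+O(\tau))\,\mu(h^{2}_{\tau}a,h^{1}_{\tau}a).
  \end{equation*}
  This proves the inequality for differences. Taking $H_{1}=0$ shows $\mu'(a,-H)=\mu'(a,H)$, which gives it for sums. Finally, $t\mapsto \mu(a_{0},a_{t})$ is Lipschitz, and its derivative is at most $\mu'(a_{t},H_{t})$ almost everywhere.
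\end{proof}

\subsection{The cut-off focusing flow}
\label{sec:focusing}

Fix a supporting open book of $Y$ with binding $\Gamma$ and fibration $\theta$. Choose an ideal Giroux form $\beta$; see \cite{CM,HS}. This is a contact form for $\xi$ on $Y\setminus \Gamma$ with $\d\theta(R_{\beta})>0$, equal to $\d\theta+r^{-2}\beta_{\Gamma}$ on a tube $\set{r\le r_{0}}$ around $\Gamma$. It makes each page a Liouville manifold. Let $L$ and $L'$ be the skeleta of the pages $\theta=\pi$ and $\theta=0$.

By \cite{Gir,BCHH} one can always choose the pages to be Weinstein. Then there are compact sets:
\begin{equation}\label{eq:filtration}
  \emptyset=L_{0}\subset L_{1}\subset\dots\subset L_{J}=L,
\end{equation}
such that each $L_{j}\setminus L_{j-1}$ is an open isotropic cell.

\begin{lemma}\label{lemma:focusing}
  There is a contact flow $\phi_{t}$ which carries any compact subset of $Y\setminus L$ into any neighbourhood of $L'$. Moreover, there is $C_{1}$ such that:
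  \begin{equation*}
    \abs{\varphi}\le d_{L,0}(\id,\varphi)+C_{1}\quad\text{for all }\varphi\in \G(Y).
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $b(r)$ be concave, equal to $r$ near $0$, with $b'>0$ for $r<r_{0}$ and $b=b_{0}$ constant for $r\ge r_{0}$. Extend it to $Y$ by $b_{0}$. Then $b^{2}\beta$ is a contact form on all of $Y$. Let $X$ be the contact vector field with Hamiltonian $-b\sin\theta$ for this form, and let $\phi_{t}$ be its flow. Off the binding:
  \begin{equation}\label{eq:scaling}
    \mathcal{L}_{X}\beta=-b^{-1}\cos\theta\,\d\theta(R_{\beta})\,\beta.
  \end{equation}
  Put $q=b\cos\theta$ and $e=rb'/(2b)\in[0,1/2]$. One computes:
  \begin{equation*}
    \d q(X)=\begin{cases}
      \sin^{2}\theta\;\d\theta(R_{\beta})&\text{outside the tube},\\
      e\cos^{2}\theta+(1-e)\sin^{2}\theta&\text{inside the tube}.
    \end{cases}
  \end{equation*}
  Thus $q$ strictly increases, except on the two compact pieces of pages where $\abs{q}=b_{0}$. On the page $\theta=\pi$ the field $X$ is a positive multiple of the Liouville field, and on $\theta=0$ it is a negative multiple. Consequently $N=\set{q\ge b_{0}/2}$ is forward invariant, every point of $Y\setminus L$ enters its interior, and $\bigcap_{t}\phi_{t}(N)=L'$. This proves the first claim.

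  By \eqref{eq:scaling}, the scaling factor of $\phi_{t}$ decays exponentially on $N$ as $t\to\infty$. It also decays exponentially on $\bd N$ as $t\to-\infty$, since $\bd N$ flows backwards into $\set{q\le -b_{0}/2}$. The Hamiltonian $h=\alpha(X)$ satisfies $h\circ\phi_{t}=m_{\phi_{t}}h$. Hence there is $C$ with:
  \begin{equation*}
    \int_{-\infty}^{0}\max_{\phi_{t}(\bd N)}\abs{h}\,\d t+\int_{0}^{\infty}\max_{\phi_{t}(N)}\abs{h}\,\d t<C.
  \end{equation*}
  Let $s$ be an isotopy supported in $Y\setminus L$, and hence in some $\phi_{-T}(N)$. Cutting off the flow along the moving boundary gives an isotopy which carries $\phi_{-T}(N)$ onto $N$. Follow it by the flow for time $T'$, cut off along the images of $N$. The composite $f$ has $\abs{f}<C$, while $\abs{fsf^{-1}}\to 0$ as $T'\to\infty$. Therefore $\abs{s}\le 2C$, and Lemma \ref{lemma:cutoff} completes the proof.
\end{proof}

\subsection{Sets which move for free}
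\label{sec:slack}

Call a closed set $A\subset O$ \emph{slack} at $p\in A$ if there are compactly supported functions $F,G$, vanishing on $A$, whose contact vector fields satisfy $\d\alpha(X_{F},X_{G})\ne 0$ at $p$.

This holds if, near $p$, the set $A$ lies in a submanifold $M$ such that $T_{p}M\cap\xi_{p}$ is not coisotropic in $\xi_{p}$. Indeed, the vectors $X_{F}(p)$ with $F|_{M}=0$ fill the symplectic orthogonal of that subspace. In particular it holds if $\dim(T_{p}M\cap \xi_{p})<n$, or if $M$ is a contact submanifold of codimension two.

\begin{lemma}\label{lemma:slack}
  If $A$ is slack at every point of $A\cap\supp H$, then the flow of $H$ satisfies $d_{A,0}(\id,h_{t})=0$. If $A$ is slack everywhere, then $d_{A,0}$ vanishes identically.
\end{lemma}
\begin{proof}
  By \eqref{eq:lipschitz}, the elements $g$ with $d_{A,0}(\id,g)=0$ form a subgroup. It contains the flow of every function vanishing on $A$, since a contact flow preserves the zero set of its Hamiltonian.

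  On the common zero set of $F$ and $G$, the contact bracket is given, up to a sign convention, by $\set{fF,G}=f\,\d\alpha(X_{F},X_{G})$. A partition of unity therefore gives a finite sum $H=H_{0}+\sum\set{F_{i},G_{i}}$ in which $H_{0},F_{i},G_{i}$ all vanish on $A$.

  Let $c_{\sigma}$ be the product of the time-$\sigma^{2}$ flow of $H_{0}$ and the commutators of the time-$\sigma$ flows of $F_{i}$ and $G_{i}$. Then $c_{\sigma}$ lies in the subgroup, and it agrees with $h_{\sigma^{2}}$ to second order in $\sigma$. Thus $d_{A,0}(\id,h_{\tau})=O(\tau^{3/2})$. Subdividing $[0,t]$ and using \eqref{eq:lipschitz} proves the first claim. If $A$ is slack everywhere, apply this to the flows $a^{-1}h_{\tau}a$ and use Lemma \ref{lemma:dini}.
\end{proof}

\subsection{Cancelling a Hamiltonian in a chart}
\label{sec:charts}

\subsubsection{The local model}

For $0\le k\le n$, consider $J^{1}\R^{k}\times\C^{n-k}$ with coordinates $(x,y,z,w)$. Its contact form is $\alpha_{0}=\d z-y\,\d x+\lambda$, where $\lambda$ is the radial Liouville form. Call $\max(\abs{y},\abs{z},\abs{w})$ the \emph{height} of a point, and set:
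\begin{align*}
  Q&=\set{\abs{x}\le 4,\ \text{height}\le 4},& Q^{1}&=Q\cap\set{\text{height}<1},\\
  E&=Q\cap\set{\abs{x}\ge 1},& D&=Q\cap\set{\text{height}=0}.
\end{align*}
We call $D$ the \emph{core} and $E$ the \emph{end}; if $k=0$ the end is empty. A \emph{$k$-chart} in $Y$ is a coorientation preserving contact embedding of $Q$.

For a positive function $v(x)$, define:
\begin{equation*}
  M_{v}(x,y,z,w)=(x,\ vy+z\,\d v,\ vz,\ \sqrt{v}\,w),\qquad M_{v}^{*}\alpha_{0}=v\alpha_{0}.
\end{equation*}
When $v$ is a constant $\delta$ we write $\sigma_{\delta}$; these maps focus onto the core as $\delta\to 0$.

Fix $F_{0}:\R^{k}\to[0,1]$ equal to $1$ on $\set{\abs{x}\le 2}$ and supported in $\set{\abs{x}<3}$. Its contact flow is the translation:
\begin{equation*}
  T_{t}(x,y,z,w)=(x,\ y+t\,\d F_{0},\ z+tF_{0},\ w).
\end{equation*}
Put $\nu(t)=\min(t,1)$ on $[0,2]$, and extend it by $\nu(t+2)=\nu(t)+1$.

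\begin{lemma}\label{lemma:loop}
  Let $Z\subset Q^{1}$ be compact and slack at all of its points with $\abs{x}<3$, and let $\eta>0$. There are a neighbourhood $\U$ of $Z$ in $Q^{1}$, and a closed path $\rho_{t}$, $t\in[0,2]$, based at the identity in $\G(\set{\abs{x}<3})$, such that:
  \begin{equation}\label{eq:loop}
    \int_{0}^{2}\sup_{p\in\U}\abs{\alpha_{0}\big(\bd_{t}(T_{\nu(t)}\rho_{t}(p))\big)}\d t<\eta.
  \end{equation}
\end{lemma}
\begin{proof}
  Let $\tilde{T}_{t}$ be a compactly supported cut-off of $T_{t}$ which agrees with it on $Q$ for $t\in[0,1]$. By Lemmas \ref{lemma:slack} and \ref{lemma:cutoff}, we have $\tilde{T}_{1}=f_{1}s$, where $f_{t}$ has length less than $\eta$ and $s$ is supported away from $Z$.

  Take a larger cut-off $\hat{T}_{t}$, so that also $\hat{T}_{t}^{-1}=T_{t}^{-1}$ on $f_{t}(Q)$. Put $\rho_{t}=\hat{T}_{t}^{-1}f_{t}$ for $t\in[0,1]$. The element $\rho_{1}=\hat{T}_{1}^{-1}\tilde{T}_{1}s^{-1}$ is represented by an isotopy which is the identity on a neighbourhood $\U$ of $Z$. Follow this isotopy backwards for $t\in[1,2]$. Then $T_{\nu(t)}\rho_{t}=f_{\nu(t)}$ on $\U$.
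\end{proof}

We call such a pair $(\U,\rho)$ an \emph{$\eta$-model}, and we denote the length of $\rho$ by $\Lambda$.

\subsubsection{The growth rate of a compact set}

For $A\subset Y$ compact, let $g(A,\kappa)$ be the infimum of the numbers $c\ge 0$ with the following property. There is $C$ such that, for every $\varphi\in\G(Y)$, some $\gamma\in\G(Y)$ satisfies:
\begin{equation*}
  \abs{\gamma}\le C\qquad\text{and}\qquad d_{A,\kappa}(\id,\varphi\gamma)\le c\abs{\varphi}+C.
\end{equation*}
The number $g(A,\kappa)$ is monotone in $A$ and in $\kappa$, and $g(\emptyset,\kappa)\le\kappa$. By \eqref{eq:right} and \eqref{eq:lipschitz}, we have $g(\psi(A),\kappa)=g(A,\kappa)$ for all $\psi\in\G(Y)$.

\begin{lemma}\label{lemma:growth}
  If $g(L,0)<1$, then the norm is bounded on $\G(Y)$.
\end{lemma}
\begin{proof}
  Choose $c<1$ and $C$ as in the definition. Lemma \ref{lemma:focusing} gives $\abs{\varphi}\le\abs{\varphi\gamma}+C\le c\abs{\varphi}+2C+C_{1}$.
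\end{proof}

\subsubsection{The main estimate}

The next lemma removes the middle of a chart from $A$, at the price of a larger weight. It is essential that the new weight depends only on the model, and not on $A$ or on the charts.

\begin{lemma}\label{lemma:chart}
  Let $(\U,\rho)$ be an $\eta$-model, and let $Q_{i}$ be finitely many disjoint $k$-charts with ends $E_{i}$. Suppose that the compact set $A$ meets each $Q_{i}$ only in its copy of $\U$. Put:
  \begin{equation*}
    A'=\Big(A\setminus\bigcup\Int Q_{i}\Big)\cup\bigcup E_{i}.
  \end{equation*}
  If $\kappa'\ge 3\eta+\kappa(13+3\Lambda)$, then $g(A,\kappa)\le g(A',\kappa')$.
\end{lemma}
\begin{proof}
  All constructions are performed in all charts simultaneously. We write $Q,E,D$ for the unions of the charts, of their ends, and of their cores.

  \emph{Focusing onto the core.} Let $\chi(x)\in[0,1]$ equal $1$ for $\abs{x}\le 3$, vanish near $\abs{x}=4$, and satisfy $\abs{\d\chi}\le 2$. For $\delta\in(0,1]$, the maps $M_{1-(1-\delta)\chi}$ send $Q^{1}$ to height less than $3$. Their velocity in $\delta$ has $\alpha_{0}$-component $\chi z$, which is bounded. Cutting off gives $\gamma_{\delta}\in\G(Y)$, supported in $Q$ and equal to these maps on $A\cap Q$, with $\abs{\gamma_{\delta}}\le C_{0}$ independently of $\delta$. Put:
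  \begin{equation*}
    A_{\delta}=\gamma_{\delta}(A),\qquad \mu=\limsup_{\delta\to 0}d_{A_{\delta},\kappa}.
  \end{equation*}
  Then $\mu$ is a pseudo-distance satisfying \eqref{eq:lipschitz}.

  It suffices to prove $\mu\le d_{A',\kappa'}$. Indeed, for any $\varphi,\gamma$ and all sufficiently small $\delta$, this inequality and \eqref{eq:right} give:
  \begin{equation*}
    d_{A,\kappa}(\id,\varphi\gamma\gamma_{\delta})\le (1+\kappa)C_{0}+d_{A',\kappa'}(\id,\varphi\gamma)+1,
  \end{equation*}
  and $\abs{\gamma\gamma_{\delta}}\le\abs{\gamma}+C_{0}$. By Lemma \ref{lemma:dini}, we must therefore show:
  \begin{equation}\label{eq:goal}
    \mu'(a,H)\le\max_{a(A')}\abs{H}+\kappa'\max\abs{H}\quad\text{for all }a,H.
  \end{equation}

  Let $B=(A\setminus\Int Q)\cup(Q\cap\set{\abs{x}\ge 3})$, which is a subset of $A'$. The set $A_{\delta}\setminus B$ lies in arbitrarily small neighbourhoods of $D$ as $\delta\to 0$. Hence:
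  \begin{equation}\label{eq:basic}
    \mu'(a,H)\le\max_{a(B\cup D)}\abs{H}+\kappa\max\abs{H}.
  \end{equation}

  \emph{Inserting a fast loop.} Fix $a$, and let $u$ be a positive smooth function on $D$. We claim that there is a function $H_{u}$, vanishing on $a(B)$, such that $H_{u}\circ a=uF_{0}$ on $D$, and:
  \begin{equation}\label{eq:claim}
    \max\abs{H_{u}}\le 2\max u,\qquad \mu'(a,H_{u})\le\big(\eta+\kappa(2+\Lambda)\big)\max u.
  \end{equation}

  Write $a^{*}\alpha=m\alpha_{0}$ on $Q$. Choose $r<3$ so that $F_{0}$ and $\rho$ are supported in $\set{\abs{x}\le r}$. Choose $v(x)>0$ with $mv=u$ on $D\cap\set{\abs{x}\le r}$ and $v=1$ near $\set{\abs{x}\ge 3}$. Let $P_{s}$ be the flow of the $\alpha_{0}$-Hamiltonian $vF_{0}$, cut off outside a thin neighbourhood of $D$. Let $H_{u}$ generate $aP_{s}a^{-1}$. If the neighbourhood is thin enough, then $H_{u}$ has all the stated properties except possibly the last.

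  To prove the last one, choose $\omega\in\G(\set{\abs{x}<3})$ equal to $M_{v}$ on $Q^{1}\cup\supp\rho$. Extend $\rho$ periodically. Given small $\tau>0$, take $\delta\ll\tau$, put $l=\lfloor\tau/\delta\rfloor$, and consider the path:
  \begin{equation*}
    c_{t}=a\,P_{\delta\nu(t)}\,\big(\sigma_{\delta}\,\omega\,\rho_{t}\,\sigma_{\delta}^{-1}\big),\qquad t\in[0,2l].
  \end{equation*}
  The last factor is supported in $Q$, and has norm $O(\delta)$ at $t=0$ and $t=2l$. Thus the endpoints of $c_{t}$ differ from $a$ and $aP_{\tau}$ by elements of norm $O(\delta)$.

  On $Q^{1}\cup\supp\rho$ one has $P_{\delta s}\sigma_{\delta}M_{v}=\sigma_{\delta}M_{v}T_{s}$ for $0\le s\le l$. For $p$ in this set it follows that:
  \begin{equation}\label{eq:microscopic}
    c_{t}(\sigma_{\delta}p)=a\,\sigma_{\delta}M_{v}\big(T_{\nu(t)}\rho_{t}(p)\big).
  \end{equation}
  The map $a\sigma_{\delta}M_{v}$ pulls $\alpha$ back to $\delta mv\,\alpha_{0}$. In \eqref{eq:microscopic}, the function $m$ is evaluated at points which tend to $D$ as $\tau\to 0$, and only points with $\abs{x}\le r$ move. The relevant factor is therefore at most $\delta(\max u+o(1))$.

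  The path is stationary on $B$, and the remaining points of $A_{\delta}$ have the form $\sigma_{\delta}p$ with $p\in\U$. By \eqref{eq:loop}, each of the $l$ periods contributes at most $\delta\eta(\max u+o(1))$ to $\ell_{A_{\delta},0}(c)$.

  The Hamiltonian of $c_{t}$ on $Y$ is the sum of $\delta\nu'(t)H_{u}$ and the transported Hamiltonian of $\rho$. So each period has length at most $\delta(2+\Lambda)(\max u+o(1))$. Since $l\delta\le\tau$, letting $\delta\to 0$ gives:
  \begin{equation*}
    \mu(a,aP_{\tau})\le\tau\big(\eta+\kappa(2+\Lambda)\big)(\max u+o(1)).
  \end{equation*}
  This proves \eqref{eq:claim}.

  \emph{Decomposing $H$.} Let $h>\max\abs{H}$. Let $\chi_{1}(x)\in[0,1]$ equal $1$ for $\abs{x}\le 1$ and vanish for $\abs{x}\ge 2$. On $D$ define the positive functions $u_{1}=\chi_{1}\cdot(H\circ a)+h$ and $u_{2}=h$. Write:
  \begin{equation*}
    H=H_{u_{1}}-H_{u_{2}}+H_{0}.
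  \end{equation*}
  Then $H_{0}\circ a=H\circ a$ on $B$, and $H_{0}\circ a=(1-\chi_{1})(H\circ a)$ on $D$. The latter function vanishes outside $E$. Thus $\abs{H_{0}}\le\max_{a(A')}\abs{H}$ on $a(B\cup D)$, while $\max\abs{H_{0}}\le 7h$.

  Apply \eqref{eq:basic} to $H_{0}$ and \eqref{eq:claim} to the other two terms. Since $\max u_{1}+\max u_{2}\le 3h$, Lemma \ref{lemma:dini} yields:
  \begin{equation*}
    \mu'(a,H)\le\max_{a(A')}\abs{H}+7\kappa h+3h\big(\eta+\kappa(2+\Lambda)\big).
  \end{equation*}
  This implies \eqref{eq:goal}.
\end{proof}

\subsection{Removing isotropic cells}
\label{sec:cells}

Let $g^{*}(S,\kappa)$ be the infimum of $g(A,\kappa)$ over compact neighbourhoods $A$ of $S$.

Suppose that $S\subset S'$ are compact, and that $S'\setminus S$ is an isotropic submanifold consisting of finitely many open $k$-cells. Call the pair \emph{admissible} if one of the following holds:
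\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $k<n$;
\item\label{A2} $k=n\ge 2$, and each cell is loose in the complement of the rest of $S'$;
\item\label{A3} $k=n=1$, and for every $N$ the cells are obtained from some collection of Legendrian cells in $Y\setminus S$ by stabilizing each one $N$ times with equal signs.
\end{enumerate}
By \ref{F3} and \ref{F4}, the pair is admissible whenever each cell can be joined to an overtwisted disk in $Y\setminus S'$ by an arc which otherwise avoids $S'$.

\begin{lemma}\label{lemma:cells}
  For every $\kappa'>0$ there is $\kappa\in(0,\kappa']$, depending only on $\kappa'$ and $n$, such that $g^{*}(S',\kappa)\le g^{*}(S,\kappa')$ for all admissible pairs.
\end{lemma}
\begin{proof}
  We first choose one model for each $k$, with $\eta=\kappa'/6$. For $k<n$, apply Lemma \ref{lemma:loop} to $Z=D$, and put $\Sigma=D$.

  For $k=n$, choose a smooth $\zeta(x)\in[0,1)$ which is positive exactly when $\abs{x}<3$, and apply Lemma \ref{lemma:loop} to:
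  \begin{equation*}
    Z=\set{y=(\zeta(x),0,\dots,0),\ z=0}\subset Q.
  \end{equation*}
  This is allowed because $\alpha_{0}|_{Z}=-\zeta\,\d x_{1}$. We then choose a Legendrian disk $\Sigma\subset\U$ which agrees with $D$ near its boundary, as follows.

  If $n\ge 2$, the linear isotopy from $D$ to $Z$ makes $Z$ a formal Legendrian. Applying \ref{F2} inside $\U$ gives a loose $\Sigma$ which is formally isotopic to $D$.

  If $n=1$, put $G(x)=\int_{-4}^{x}\zeta$. The strict map $(x,y,z)\mapsto(x,y-\zeta,z-G)$ sends $Z$ to $\set{y=0,\ z=-G(x)}$. Approximate the descending graph of $-G$ by a front which descends in narrow switchbacks of small slope. This front has no crossings, and all its cusps are traversed downwards. Its preimage $\Sigma\subset\U$ is therefore an $N$-fold stabilization of $D$ with equal signs, for some $N$.

  Let $\Lambda$ bound the lengths of the loops in these $n+1$ models, and put $\kappa=\kappa'/(26+6\Lambda)$.

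  Now let $A$ be a compact neighbourhood of $S$. In case \ref{A3}, first replace the cells by their $N$-fold destabilizations. Each cell lies in $\Int A$ outside a compact disk. The isotropic neighbourhood theorem, followed by a rescaling $\sigma_{\epsilon}$, gives disjoint thin $k$-charts $Q_{i}\subset Y\setminus S$, one for each cell, such that:
  \begin{itemize}
  \item the cells meet the charts exactly in their cores;
  \item the ends $E_{i}$, and the parts of the cells outside the charts, lie in $\Int A$.
  \end{itemize}
  Replace each core by $\Sigma$, and let $S''$ be the union of $S$ and the new cells. Then $S''$ is the image of $S'$ under a contact isotopy. In case \ref{A1} nothing has changed, and in case \ref{A2} this follows from \ref{F2}. In case \ref{A3} it holds provided the signs match, which we arrange by precomposing charts with $(x,y,z)\mapsto(-x,-y,z)$.

  A sufficiently small compact neighbourhood of $S''$ meets each chart inside $\U$, and lies in $A$ outside the interiors of the charts. Lemma \ref{lemma:chart} gives $g^{*}(S',\kappa)=g^{*}(S'',\kappa)\le g(A,\kappa')$.
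\end{proof}

\begin{lemma}\label{lemma:submanifold}
  For every $\kappa'>0$ there is $\kappa>0$, depending only on $\kappa'$ and $n$, with the following property. Let $S\subset S'$ be compact, with $S'\setminus S$ an isotropic submanifold. If it is Legendrian, assume that each of its points can be joined to an overtwisted disk in $Y\setminus S'$ by an arc which otherwise avoids $S'$. Then $g^{*}(S',\kappa)\le g^{*}(S,\kappa')$.
\end{lemma}
\begin{proof}
  Let $A$ be a compact neighbourhood of $S$, and smoothly triangulate $S'\setminus S$. The union of $S$ with all closed simplices contained in $\Int A$ is compact, and $A$ is a neighbourhood of it. Only finitely many simplices remain. Add them in order of dimension, applying Lemma \ref{lemma:cells} at most $n+1$ times.
\end{proof}

\subsection{Threading the skeleton through an overtwisted disk}
\label{sec:threading}

In this subsection $Y$ is overtwisted and the pages are Weinstein.

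\subsubsection{Clearing a ball away from its axis}

On $\R^{3}$ use cylindrical coordinates $(s,\vartheta,z)$, where $s$ is the square of the radius, and the contact form $\cos s\,\d z+\sin s\,\d\vartheta$. Let:
\begin{equation*}
  K=\set{s\le 5\pi/4,\ \abs{z}\le 1}\times\set{\abs{w}\le R}\subset\R^{3}\times\C^{n-1}.
\end{equation*}
By \ref{F3} we can fix $R$ so that $\Int K$ is overtwisted. The \emph{axis} $Z_{K}=K\cap\set{s=0}$ is a contact submanifold of codimension two. By \ref{F1} we can fix an embedding $K\subset Y$ with overtwisted complement.

\begin{lemma}\label{lemma:clearing}
  For every $\epsilon>0$ there is $\psi\in\G(Y)$ such that $\psi(L)\cap K\subset\set{s<\epsilon}$.
\end{lemma}
\begin{proof}
  We may assume $\epsilon<\pi$. The domain $P=K\cap\set{s\ge\epsilon}$ is a smooth tubular neighbourhood of the isotropic circle $\set{s=\pi,\ z=0,\ w=0}$.

  Regard $(z+2,\vartheta)$ as polar coordinates on an annulus in $\R^{2}$. Sending $(s,\vartheta,z)$ to the direction of the covector $\cos s\,\d z+\sin s\,\d\vartheta$ is a contact embedding of the three-dimensional factor of $P$ into $ST^{*}\R^{2}\cong J^{1}S^{1}$. Multiplying $w$ by the square root of its scaling factor gives a contact embedding:
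  \begin{equation*}
    P\to J^{1}S^{1}\times\C^{n-1}.
  \end{equation*}
  The core circle is sent to a conormal lift of a round circle. This lift is isotopic to a fibre of $ST^{*}\R^{2}$, and hence to the zero section of $J^{1}S^{1}$.

  By uniqueness of tubular neighbourhoods, a sufficiently large domain $N=\set{\text{height}\le R'}$ in $J^{1}S^{1}\times\C^{n-1}$ is obtained from the image of $P$ by adding a collar. By \ref{F1}, the inclusion $P\subset Y$ extends to a contact embedding of $N$.

  The maps $\sigma_{\delta}$ contract $N$ to an isotropic circle. A generic contact isotopy makes this circle disjoint from $L$, because $1+n<2n+1$. Thus some contact isotopy displaces $P$ from $L$, and we let $\psi$ be its inverse.
\end{proof}

\subsubsection{A chart adapted to the axis}

Write $Q^{0}=Q^{1}\setminus E$ for the central part of a chart.

\begin{lemma}\label{lemma:position}
  There are an $n$-chart $Q\subset K$ and an overtwisted disk $\Delta\subset K$ such that $\Delta$ is disjoint from the end $E$, and the axis $Z_{K}$ is disjoint from the compact set:
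  \begin{equation*}
    \Xi=(Q\setminus Q^{1})\cup(\Delta\setminus Q^{0}).
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $Y_{*}$ be the overtwisted sphere in \ref{F3}. The skeleta $L_{*},L_{*}'$ of two of its pages are Legendrian spheres.

  Choose a closed disk $\set{\abs{x}\le 4}$ in $L_{*}$, so that $L_{*}\setminus\set{\abs{x}<1}$ is also a disk. A Legendrian disk can be contracted into an arbitrarily small ball by a contact isotopy. Hence there is an overtwisted disk $\Delta\subset Y_{*}$ which meets $L_{*}$ only in $\set{\abs{x}<1}$. Thicken $\set{\abs{x}\le 4}$ to a chart $Q$, so thin that $Q\cap L_{*}$ is its core and $E\cap\Delta=\emptyset$. The resulting set $\Xi$ is disjoint from $L_{*}$.

  By Lemma \ref{lemma:focusing}, the focusing flow of $Y_{*}$ carries $\Xi$ into arbitrarily small neighbourhoods of $L_{*}'$. Remove from $Y_{*}$ a small open ball, centred on $L_{*}$, whose closure avoids $Q$, $\Delta$, $L_{*}'$ and the forward orbit of $\Xi$. What remains is a closed ball $\Pi$, and \ref{F1} gives a contact embedding $j:\Pi\to\Int K$ with overtwisted complement.

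  After a contact isotopy supported in $\Int K$, we may assume that $j(L_{*}')$ avoids $Z_{K}$. For $n=1$ this is general position. For $n\ge 2$, the sphere $j(L_{*}')$ is loose in $\Int K$ by \ref{F3}, and it is smoothly isotopic into a small ball disjoint from $Z_{K}$. By \ref{F2} that ball contains a loose Legendrian in the same formal class, and the two are isotopic.

  Finally, precompose $j$ with the focusing flow for a long time, cut off inside $\Pi$. Then $j(\Xi)$ avoids $Z_{K}$, and we take the images of $Q$ and $\Delta$.
\end{proof}

\subsection{Completing the proofs}
\label{sec:conclusion}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
  The order of the choices matters, since the position of $L$ will depend on the model.

  First fix the filtration \eqref{eq:filtration}, and fix $Q,\Delta,\Xi$ as in Lemma \ref{lemma:position}. Put $\kappa_{-1}=1/2$. For $j=0,\dots,J$, let $\kappa_{j}$ be the number which Lemma \ref{lemma:submanifold} assigns to $\kappa'=\kappa_{j-1}$. These numbers depend only on $n$ and $j$.

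  Next, the compact set $Z=Z_{K}\cap Q$ lies in $Q^{1}$ and is slack everywhere. Lemma \ref{lemma:loop} provides an $\eta$-model $(\U,\rho)$ for it, with $\eta=\kappa_{J}/3$.

  Last, by Lemma \ref{lemma:clearing} we can choose $\psi$ such that:
  \begin{equation*}
    \psi(L)\cap Q\subset\U\qquad\text{and}\qquad\psi(L)\cap\Xi=\emptyset.
  \end{equation*}

  Consider the compact sets $S_{j}=E\cup(\psi(L_{j})\setminus\Int Q)$. Since $\psi(L)$ meets $\bd Q$ only in $E$, each $S_{j}\setminus S_{j-1}$ is an open subset of an isotropic cell.

  The disk $\Delta$ is disjoint from $S_{J}$. Indeed, $\Delta$ avoids $E$, and its points outside $\Int Q$ belong to $\Xi$. Moreover $Y\setminus S_{J}$ is connected, because $E$ is a tubular neighbourhood of an $(n-1)$-sphere and the cells have codimension at least two. Hence Lemma \ref{lemma:submanifold} applies to every pair $S_{j-1}\subset S_{j}$.

  A contact isotopy carries $S_{0}=E$ into any given neighbourhood of the isotropic sphere $D\cap\set{\abs{x}=2}$. To see this, apply $\sigma_{\delta}$ with $\delta$ small, and then the lift of a radial contraction of the annulus $1\le\abs{x}\le 4$. This sphere has dimension $n-1$, so Lemma \ref{lemma:submanifold} gives $g^{*}(S_{0},\kappa_{0})\le g^{*}(\emptyset,\kappa_{-1})$. Altogether:
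  \begin{equation*}
    g^{*}(S_{J},\kappa_{J})\le\dots\le g^{*}(S_{0},\kappa_{0})\le g^{*}(\emptyset,1/2)\le 1/2.
  \end{equation*}
  Now apply Lemma \ref{lemma:chart} to $A=\psi(L)$ and the chart $Q$, with $\kappa=0$ and $\kappa'=\kappa_{J}=3\eta$. Here $A'=S_{J}$, and so:
  \begin{equation*}
    g(L,0)=g(\psi(L),0)\le g(S_{J},\kappa_{J})\le 1/2.
  \end{equation*}
  Lemma \ref{lemma:growth} shows that the norm is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:tight}]
  In case (a), every pair $L_{j-1}\subset L_{j}$ is admissible. Repeated use of Lemma \ref{lemma:cells} gives $g(L,0)\le g^{*}(\emptyset,1/2)\le 1/2$, and Lemma \ref{lemma:growth} applies.

  In case (b), use the open book with page $W$ and trivial monodromy. If $\dim W\ge 4$, each $n$-cell of the skeleton crosses the belt sphere of the corresponding subcritical handle of $W\times\C$ exactly once. The skeleton is therefore loose by \cite{CaM}, as observed in \cite{HS}, and (a) applies.

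  For $S^{1}\times S^{2}$, the skeleton is the standard Legendrian circle passing once over the handle. It is isotopic to its own double stabilization with opposite signs \cite{DG2}. Hence it is an $N$-fold positive stabilization for every $N$. We decompose it into a point and a cell of type \ref{A3}, and conclude as in (a).

  In case (c), use the open book with page $W\times\C$ and trivial monodromy. The skeleton of a page lies in the ideal boundary of $W\times\set{0}\times\C$, which is a contact submanifold of codimension two. Thus $d_{L,0}$ vanishes by Lemma \ref{lemma:slack}, and Lemma \ref{lemma:focusing} completes the proof.
\end{proof}

\end{document}
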